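\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Stable Exponential Mixers and\\ Mixers with Finitely Many Fourier Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that exponential mixing by a steady incompressible flow can be an open property in Euclidean space. In a closed pipe containing three braided tubes there is a velocity field all of whose $C^2$-small smooth perturbations, incompressible and tangent to the walls, mix exponentially. We also prove that in every dimension $d\ge3$ the torus $\T^d$ carries a steady exponential mixer that is a trigonometric polynomial. Both results follow from a decay of correlations theorem for singular hyperbolic flows and their torus extensions, which requires no smoothness of the strong stable foliation.
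\end{abstract}

\section{Introduction}

A scalar carried without diffusion by a steady incompressible fluid solves
\begin{equation}\label{1.1}
\rho_t+u\cdot\nabla\rho=0,\qquad \nabla\cdot u=0 .
\end{equation}
The fluid will occupy either the flat torus $\T^d$ or a bounded smooth domain $\Omega$. In the second case we impose the no-flow condition, so that $u$ is tangent to $\partial\Omega$. We are interested in fields that mix all initial data at the fastest possible rate, which is exponential \cite{CL}.

\begin{definition}\label{D1}
A flow $\Phi_t$ preserving a finite measure $\mu$ is an \emph{exponential mixer} if there are $C,c>0$ such that for all Lipschitz $F,G$ with $\int F\,d\mu=0$ and all $t\ge0$,
\[
\Big|\int F\,(G\circ\Phi_t)\,d\mu\Big|\le Ce^{-ct}\|F\|_{\rm Lip}\|G\|_{\rm Lip}.
\]
We use the same term for a divergence-free field whose flow has this property for Lebesgue measure.
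\end{definition}

{\it Remark.} By mollification, mean-zero solutions of \eqref{1.1} then satisfy $\|\rho(t)\|_{H^{-s}}\le C_se^{-c_st}\|\rho(0)\|_{H^s}$ for each $s>0$, and all mean-zero $L^2$ solutions tend weakly to zero. So $u$ is an almost-universal exponential mixer in the sense of \cite{EZ}.
\smallskip

The exponentially mixing flows of \cite{ACM,YZ} depend on the initial datum. Elgindi and Zlato\v s \cite{EZ} removed this dependence, using time-periodic H\"older continuous fields. They asked for smooth examples on $\T^d$ with $d\ge3$ and for time-independent ones, and they stressed the importance of bounded Euclidean domains. Spatially regular examples with random time dependence were then found in \cite{BBP,BCG}, and a time-periodic Lipschitz example in \cite{ELM}. Recently, Jiang and Zhang \cite{JZ} constructed a smooth steady exponential mixer on $\T^3$, and hence on $\T^{3m}$. Away from four circles their flow is conjugate to a smooth Anosov flow, and it inherits its mixing through this conjugacy.

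Such a conjugacy requires exact relations among the Taylor coefficients of the field, and a general perturbation destroys them. A real velocity field cannot be prescribed exactly, and the model flows studied in the physical literature usually consist of finitely many Fourier modes. This leaves two basic questions.
\begin{enumerate}[(A)]
\item Is there a domain in $\R^3$ on which the steady exponential mixers contain an open set?
\item Is there a steady exponential mixer on $\T^d$ that is real analytic, or even a trigonometric polynomial?
\end{enumerate}
We answer both in the affirmative.

\begin{theorem}\label{T1}
\begin{enumerate}[(i)]
\item There are a bounded smooth domain $\Omega\subseteq\R^3$, obtained by removing three braided tubes from a solid torus, and a nowhere vanishing divergence-free $u_*\in C^\infty(\overline\Omega)$ tangent to $\partial\Omega$, with the following property. Every divergence-free $u\in C^\infty(\overline\Omega)$ that is tangent to $\partial\Omega$ and close enough to $u_*$ in $C^2$ is an exponential mixer.
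\item For each $d\ge3$ there is a time-independent divergence-free trigonometric polynomial on $\T^d$ that is an exponential mixer. For $d\ge4$ it can be chosen without zeros.
\item There are four disjoint smooth circles in $\T^3$ and a smooth divergence-free $u_*$ tangent to them, such that every smooth divergence-free $u$ that is tangent to these circles and close enough to $u_*$ in $C^3$ is an exponential mixer.
\end{enumerate}
\end{theorem}

{\it Remarks.} 1. Part (i) holds on every bounded smooth domain whose closure is diffeomorphic to $\overline\Omega$, so the shapes of the pipe and tubes do not matter. A random steady field whose law has full support is an exponential mixer there with positive probability.
\smallskip

2. The range of $d$ in (ii) is optimal, because smooth steady flows in two dimensions have zero entropy and cannot mix exponentially \cite{DKR}.
\smallskip

3. Tangency in (iii) can be replaced by 32 scalar equations (see Section \ref{S3.3}). Some constraint is to be expected on $\T^3$. Indeed, $C^1$-robustly transitive incompressible flows on closed three-manifolds are Anosov \cite{ArM}, and $\T^3$ has no Anosov flows \cite{PT}.
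\smallskip

4. We do not estimate the mixing rates or the degree of the polynomial in (ii). We also do not settle whether $\T^2$ has a smooth time-periodic exponential mixer, or whether $\T^3$ has a steady one without zeros.

\bigskip
{\bf Related results in dynamical systems.}
Our fields are perturbations of an Anosov flow blown up along periodic orbits, an operation used by Fried \cite{F}. The particular Anosov flow and the passage from it to $\T^3$ are taken from \cite{JZ}. Braided pipes were proposed as mixing devices, on topological grounds, by Boyland, Aref, and Stremler \cite{BAS}. The idea of obtaining analytic examples from stability under finitely many constraints appears in Gerber's work on pseudo-Anosov maps \cite{G}.

A general perturbation of a blown-up Anosov flow does not blow down to a smooth flow. Its return map is only Lipschitz and its return time is discontinuous, so the theorems of Tsujii \cite{T} and Tsujii and Zhang \cite{TZ} on three-dimensional Anosov flows do not apply. The theorems for singular flows in \cite{AGY,AM} need a $C^1$ strong stable foliation, which is not available here. We therefore prove the required high-frequency estimate directly, for a countable Markov coding and a vector-valued roof function. The use of majorants is due to Dolgopyat \cite{D}, and the idea of adapting the spatial scale to the temporal distance function comes from \cite{TZ}. The quantity $T_w$ below is a version of those studied in \cite{FH,T}. The new issue is that a single passage near the boundary can change it by an unbounded amount.

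\section{Discrete Time Estimates}\label{S2}

Throughout we fix an integer $n\ge0$, which will later be $d-3$.

\subsection{The return map and its coding}

Let
\[
S:=\R^2/(2\Z)^2,\qquad B:=\begin{pmatrix}13&8\\8&5\end{pmatrix},\qquad P:=\Z^2/(2\Z)^2 .
\]
We use orthonormal coordinates in which $B(x,y)=(\Lambda x,y/\Lambda)$, where $\Lambda=9+4\sqrt5>17$. The four points of $P$ are fixed by $B$. Let $\hat S$ be the compact surface obtained by taking polar coordinates $(r,\varphi)$ at each of them and allowing $r=0$. Then $B$ is also a diffeomorphism of $\hat S$.

Fix a Markov partition for $B$ into small rectangles with sides parallel to the axes \cite{AW}. Choose one of them, $\Pi_0$, such that the concentric closed rectangle $Q$ of twice the size misses $P$. Let $\cA$ be the countable set of itineraries of first returns to $\Pi_0$. We call its elements \emph{letters}, and $N(a)$ is the return time of $a\in\cA$. The transition matrix is primitive with spectral radius $\Lambda$. Hence there is $\Lambda_1<\Lambda$ such that only $O(\Lambda_1^N)$ itineraries of length $N$ avoid $\Pi_0$.

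Each letter corresponds to a vertical strip in $\Pi_0$, which returns as a horizontal strip. Fix letters $b_1,b_2$ whose closed vertical strips are disjoint and whose closed horizontal strips are disjoint. Fix also letters $a_0,\dots,a_n$ whose branches have fixed points $p_0,\dots,p_n$ on distinct $B$-orbits $O_0,\dots,O_n$. By adding small bumps near these points to the constant $(1,0,\dots,0)$, we get a smooth $\tau_*:S\to\R^{1+n}$ that equals this constant near $P$, is everywhere within $\frac14$ of it, and satisfies
\begin{equation}\label{2.1}
\operatorname{span}\Big\{\sum_{p\in O_i}\partial_x\partial_y\tau_*(p)\ :\ 0\le i\le n\Big\}=\R^{1+n}.
\end{equation}
When $n=0$ we also arrange $\tau_*(-p)=\tau_*(p)$ by adding the reflected bump. This is compatible with \eqref{2.1} because $\partial_x\partial_y$ is invariant under $p\mapsto-p$.

\begin{definition}\label{D2}
A pair $(f,\tau)$ is \emph{admissible} if $f$ is a $C^\infty$ diffeomorphism of $\hat S$ preserving a measure $\kappa\,dxdy$ with $0<\kappa\in C^\infty(\hat S)$, if $\tau\in C^\infty(\hat S;\R^{1+n})$, and if $(f,\tau)$ is $\eps_0$-close to $(B,\tau_*)$ in $C^2(\hat S)$.
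\end{definition}

The small number $\eps_0$ depends only on the above choices. We now fix an admissible pair. The constants $K\ge1$ and $c>0$, and those implicit in $\asymp$ and $O(\cdot)$, may depend on this pair and change from line to line. The constant $C$ does not depend on the pair.

Write $f(r,\varphi)=(r',\varphi')$ near $\partial\hat S$. In the orthonormal polar frames, the entries of $Df$ are $\partial_rr'$, $r^{-1}\partial_\varphi r'$, $r'\partial_r\varphi'$, and $r'r^{-1}\partial_\varphi\varphi'$. Since $r'=0$ when $r=0$, we get $\|Df-B\|\le C\eps_0$ on $S\setminus P$. Thus $f$ lifts to a map of $\R^2$ that differs from $B$ by a periodic map with small Lipschitz norm. The global Hartman theorem \cite{Pu} shows that $f$ is conjugate to $B$ on $S$ by a homeomorphism close to the identity.

Let $\Pi\subseteq Q$ be the image of $\Pi_0$ under this conjugacy. Stable and unstable leaves of $f$ are Lipschitz graphs with small slopes, so boundaries of Markov rectangles are null. Each $\om\in\cA^\Z$ determines a point of $\Pi$, and up to null sets the first return map becomes the shift $\sigma$. Let $\nu$ be the normalized restriction of $\kappa\,dxdy$ to $\Pi$. For a word $w=w_1\dots w_m$ we write $|w|=m$, we let $[w]$ be the set of sequences with $\om_0\dots\om_{m-1}=w$, and we set
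\[
\nu(w):=\nu([w]),\qquad \ell(a):=1/\nu(a)\quad\text{for }a\in\cA .
\]

We describe orbit segments in cross form, as in \cite{PY}. A lifted segment from $(x_0,y_0)$ to $(x_N,y_N)$ is determined by $(x,y):=(x_N,y_0)$, because $x_N$ is an increasing bi-Lipschitz function of $x_0$ on each horizontal line. We write
\[
x_0=X(x,y),\qquad y_N=Y(x,y),\qquad \sum_{j=0}^{N-1}\tau(x_j,y_j)=\Theta(x,y).
\]
Invariance of narrow horizontal and vertical cones gives
\begin{equation}\label{2.2}
(\Lambda+C\eps_0)^{-N}\le X_x,Y_y\le(\Lambda-C\eps_0)^{-N},\qquad |X_y|,|Y_x|\le C\eps_0 .
\end{equation}
In particular, all four derivatives are below $\frac1{10}$. For a tangent vector with initial slope $\gamma\in[-1,1]$, the final slope $\gamma'$ and the horizontal components satisfy
\begin{equation}\label{2.3}
\gamma'=Y_x+\frac{\gamma X_xY_y}{1-\gamma X_y},\qquad \frac{dx_0}{dx_N}=\frac{X_x}{1-\gamma X_y}.
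\end{equation}
The map $\gamma\mapsto\gamma'$ sends $[-1,1]$ into itself with Lipschitz constant below $\frac1{10}$.

Although $D^2f$ and $D\tau$ may blow up at $P$, cross forms obey uniform bounds. We prove this in the appendix.

\begin{lemma}\label{L1}
For each $k$ there is $K_k$ such that for all orbit segments with both endpoints in $Q$, the partial derivatives of orders $1,\dots,k$ of $X$, $Y$, $\Theta$, $\log X_x$, and $\log Y_y$ are bounded by $K_k$.
\end{lemma}

A word $w$ selects a lift of an iterate of $f$, and so defines smooth functions $X_w,Y_w,\Theta_w$ on $Q$. By \eqref{2.2}, the points $(X_w,y)$ and $(x,Y_w)$ lie in $Q$ when $(x,y)\in Q$. In the coordinates $(x,y)$ the invariant measure has density
\[
J_w:=\kappa(X_w,y)\,X_{w,x}=\kappa(x,Y_w)\,Y_{w,y}.
\]
For a concatenation $vw$, the junction point $(x',y')\in Q$ is the solution of $x'=X_w(x,y')$ and $y'=Y_v(x',y)$. With $\varrho:=1-Y_{v,x}X_{w,y}$, differentiation gives
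\begin{equation}\label{2.4}
x'_x=\frac{X_{w,x}}\varrho,\quad y'_y=\frac{Y_{v,y}}\varrho,\quad x'_y=X_{w,y}\,y'_y,\quad y'_x=Y_{v,x}\,x'_x,\quad J_{vw}=J_v\,x'_x=J_w\,y'_y .
\end{equation}

Fix $\theta\in(\frac12,1)$. Any value close enough to $1$ will do in this section. We call a function $F$ on $\cA^\Z$ \emph{regular} if $|F(\om)-F(\om')|\le K\theta^j$ whenever $j\ge0$ and $\om,\om'$ agree on $[-j,j]$. The induced function $\Theta(\om)$, given by $\Theta_{\om_0}$ along the orbit of $\om$, is regular by Lemma \ref{L1}. We will use Sinai's lemma: after increasing $\theta$, every regular $F$ can be made independent of the negative coordinates by adding $\beta-\beta\circ\sigma$, with $\beta$ bounded and regular.

\begin{lemma}\label{L2}
\begin{enumerate}[(i)]
\item We have $\nu(w)\asymp J_w$ on $Q$, $\nu(vw)\asymp\nu(v)\nu(w)$, and $\nu(w)\le K10^{-|w|}$.
\item Almost every orbit in $S$ visits $\Pi$. Also $N(a)\le K\log(2\ell(a))$, and there is $\delta>0$ such that $\sum_a\nu(a)\ell(a)^{8\delta}<\infty$.
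\item Let $p_w(\om)$ be the conditional probability that the future $\om=\om_0\om_1\dots$ is preceded by $w$. Then $p_w\asymp\nu(w)$, and $|\log p_w(\om)-\log p_w(\om')|\le K\theta^j$ if $\om,\om'$ share their first $j\ge0$ letters.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma \ref{L1} shows that $J_w$ varies by a bounded factor on $Q$. By the Markov property, the cross coordinates map $[w]$ onto a topological rectangle whose four sides are close to the corresponding sides of $\Pi_0$. This rectangle lies in $Q$ and contains the middle half of $\Pi_0$, so $\nu(w)\asymp J_w$. The rest follows from \eqref{2.2} and \eqref{2.4}.

(ii) The points with a given Markov itinerary of length $N$ lie within $K(\Lambda-C\eps_0)^{-N}$ of a stable curve of bounded length. All three claims now follow from (i), \eqref{2.2}, and the count of itineraries, provided $\Lambda_1<(\Lambda-C\eps_0)^{1-8\delta}$.

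(iii) Iterating \eqref{2.3} along the past of $\om$ defines the unstable slope $\gamma(\om)$. By Lemma \ref{L1}, both $\gamma$ and $\phi:=\log X_{\om_0,x}-\log(1-\gamma X_{\om_0,y})$ are regular. On $[w]$ we have $\sum_{j<|w|}\phi\circ\sigma^j=\log J_w+O(1)$. Hence $\nu$ is an invariant Gibbs measure for $\phi$, and we may take $\phi$ one-sided by Sinai's lemma. On a countable full shift such a measure is unique. Its transition probabilities are $e^\phi$ normalized by an eigenfunction that is H\"older and bounded above and below \cite{MU}. This gives (iii).
\end{proof}

\subsection{The twist of a word}

For $w=w_1\dots w_m$, define
\[
T_w:=\frac{\partial_x\partial_y\Theta_w}{J_w}:Q\to\R^{1+n},\qquad E(w):=\sum_{j=1}^m\big(2^{-j}+2^{-(m+1-j)}\big)\ell(w_j),
\]
and let $T(w)$ be the value of $T_w$ at the center of $Q$. The number $E(w)$ is large when a rare letter occurs near an end of $w$. Clearly
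\begin{equation}\label{2.5}
1\le E(w)\le\sum_j\ell(w_j),\qquad E(vw)\le E(v)+E(w),\qquad E(wa),E(aw)\ge\frac{E(w)+\ell(a)}2 .
\end{equation}

\begin{lemma}\label{L3}
\begin{enumerate}[(i)]
\item On $Q$ we have $|T_w|\le K\sum_j\ell(w_j)$ and $|T_w-T(w)|\le KE(w)$. Moreover,
\[
|T(vw)-T(v)-T(w)|\le K(E(v)+E(w)).
\]
\item There is a basis $c_0,\dots,c_n$ of $\R^{1+n}$ such that $|T(a_i^m)-mc_i|\le K$ for all $i$ and $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\Theta_{vw}(x,y)=\Theta_v(x',y)+\Theta_w(x,y')$ and
\[
\partial_x\partial_y[\Theta_v(x',y)]=\Theta_{v,xy}\,x'_x+x'_x\big[\Theta_{v,xx}\,x'_y+\Theta_{v,x}\,\partial_y\log x'_x\big].
\]
By \eqref{2.4}, every term in the last bracket contains $x'_y$, $y'_y$, or $Y_{v,xy}=Y_{v,y}\,\partial_x\log Y_{v,y}$. So by Lemma \ref{L1} the bracket is $J_v$ times a function bounded in $C^1$. The term $\Theta_w(x,y')$ is symmetric. Dividing by $J_{vw}$ gives
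\begin{equation}\label{2.6}
\big\|T_{vw}(x,y)-T_v(x',y)-T_w(x,y')\big\|_{C^1(Q)}\le K .
\end{equation}
For a letter, Lemmas \ref{L1} and \ref{L2} give $\|T_a\|_{C^1}\le K\ell(a)$. The first bound follows by induction. Since $|x'_x|\le\frac12$, we also have
\[
\sup|\partial_xT_{va}|\le\tfrac12\sup|\partial_xT_v|+K\ell(a),
\]
and likewise for $\partial_yT_{av}$. Thus $|\nabla T_w|\le KE(w)$. This and \eqref{2.6} give the other two bounds.

(ii) Let $p_i$ now be the fixed point of the branch $a_i$ of $f$, and let $t_m:=\kappa(p_i)T_{a_i^m}(p_i)$. Note that $\kappa$ cancels in this expression. By \eqref{2.6}, $|t_{m+m'}-t_m-t_{m'}|\le K$. Hence $t:=\lim t_m/m$ exists and $|t_m-mt|\le K$. We set $c_i:=t/\kappa(p_i)$, and the estimate follows from (i).

The computation above and Step 2 of the appendix bound $|t_{m+m'}-t_m-t_{m'}|$ using only the derivatives of orders at most two of $X_{a_i},Y_{a_i},\Theta_{a_i}$ at $p_i$. This bound is therefore uniform over admissible pairs. So $t$ is a uniform limit of continuous functions of $(f,\tau)\in C^2$. For $(B,\tau_*)$ it equals $\sum_{p\in O_i}\partial_x\partial_y\tau_*(p)$. By \eqref{2.1}, the $c_i$ form a basis when $\eps_0$ is small.
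\end{proof}

\subsection{The size of the temporal distance}

Write $\alpha.\om$ for the sequence with past $\alpha$ and future $\om$. The \emph{temporal distance} is
\[
\Delta(\om^1,\om^2;\alpha^1,\alpha^2):=\sum_{j\in\Z}\ \sum_{i,i'=1}^2(-1)^{i+i'}\,\Theta\big(\sigma^j(\alpha^{i'}.\om^i)\big).
\]
The series converges because $\Theta$ is regular. It is unchanged when a regular coboundary is added to $\Theta$. For $\xi\in\R^{1+n}\setminus\{0\}$, let
\[
D_0(w):=\nu(w)\big(|\xi|E(w)+|\xi\cdot T(w)|\big),\qquad D(w):=D_0(w)+\theta^{|w|}.
\]
No constant below depends on $\xi$ or $R$.

\begin{lemma}\label{L4}
\begin{enumerate}[(i)]
\item $D(vw),D(wv)\le K\theta^{|v|}D(w)$.
\item $D(aw),D(wa)\ge D(w)/(K\ell(a))$, and the same holds for $D_0$.
\item If $\om^1,\om^2\in[w]$, then $|\xi\cdot\Delta(\om^1,\om^2;\alpha^1,\alpha^2)|\le KD_0(w)$ for all $\alpha^1,\alpha^2$.
\item Let $R\ge2$ and $E(w)\le R$. There are words $v_1^\pm,v_2^\pm$ of length at most $K\log R$, in the letters $a_0,\dots,a_n,b_1,b_2$, such that
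\[
|\xi\cdot\Delta(\om^1,\om^2;\alpha^1,\alpha^2)|\ge R^{-K}D_0(w)
\]
whenever $\om^i\in[wv_i^+]$ and $\alpha^i$ ends with $v_i^-$ for $i=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemmas \ref{L2} and \ref{L3}, together with \eqref{2.5}, give
\[
D_0(vw)\le K\nu(v)\sum_j\ell(v_j)\,D_0(w)\le K|v|10^{-|v|}D_0(w),
\]
and the same bound for $D_0(wv)$. This proves (i). Part (ii) follows from $\nu(wa)\asymp\nu(w)/\ell(a)$, the last inequality in \eqref{2.5}, and $|T(wa)-T(w)|\le KE(wa)$.

For (iii), let $m:=|w|$. The points $\alpha.\om^1$ and $\alpha.\om^2$ lie on one unstable leaf, at distance $O(\nu(w))$. The points $\sigma^m(\alpha^1.\om^i)$ and $\sigma^m(\alpha^2.\om^i)$ lie on one stable leaf, also at distance $O(\nu(w))$. By Lemma \ref{L1}, the terms of $\Delta$ with $j<0$ or $j\ge m$ add up to $O(\nu(w))$. The other terms form a double difference of $\Theta_w$, so
\begin{equation}\label{2.7}
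\Delta=\int_{x_1}^{x_2}\!\!\int_{y_1}^{y_2}T_wJ_w\,dydx+O(\nu(w)).
\end{equation}
Here $x_i$ is the first coordinate of $\sigma^m(\alpha^1.\om^i)$ and $y_i$ is the second coordinate of $\alpha^i.\om^1$. Now (iii) follows from Lemma \ref{L3}(i).

For (iv), let $v:=a_0^j$ with $j:=\lceil\log_2R\rceil$, and pick $i$ with $|\xi\cdot c_i|\ge c|\xi|$. For every $m$, the words $vwv$ and $vwva_i^m$ have $E\le K$, and their values of $T$ differ by $mc_i+O(1)$. Given a large constant $L$, we can therefore choose $m=m(L)$ so that one of these two words, call it $w'$, has $|\xi\cdot T(w')|\ge L|\xi|$. Then $\xi\cdot T_{w'}$ has constant sign on $Q$, with modulus at least $\frac12|\xi\cdot T(w')|$.

Apply \eqref{2.7} to $w'$, with futures in $[w'b_1]$ and $[w'b_2]$, and with pasts ending in $b_1$ and $b_2$. The choice of these two letters gives $|x_2-x_1|,|y_2-y_1|\ge c$. For large $L$ the integral dominates the error, so $|\xi\cdot\Delta|\ge cD_0(w')$. By (ii), $D_0(w')\ge R^{-K}D_0(w)$. Shift invariance of $\Delta$ finishes the proof, with $v_1^-:=b_1v$ and $v_2^-:=b_2v$.
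\end{proof}

\subsection{Decay at high frequencies}

We first choose a convenient one-sided version of $\Theta$. Let $\tilde\Theta$ be the one given by Sinai's lemma. For a past $\alpha$, put
\[
H_\alpha(\om,\om'):=\sum_{j\ge1}\big[\tilde\Theta(\alpha_{-j}\dots\alpha_{-1}\om)-\tilde\Theta(\alpha_{-j}\dots\alpha_{-1}\om')\big],
\]
so that $\Delta(\om,\om';\alpha,\alpha')=H_\alpha(\om,\om')-H_{\alpha'}(\om,\om')$. Fix a past $\alpha^*$ and a future $\om^*$. Let $\beta:=H_{\alpha^*}(\cdot,\om^*)$ and $\Theta^+:=\tilde\Theta+\beta-\beta\circ\sigma$. This change replaces $H_\alpha$ by $H_\alpha-H_{\alpha^*}$. Writing $S_k$ for Birkhoff sums, we get
\begin{equation}\label{2.8}
S_k\Theta^+(v\om)-S_k\Theta^+(v\om')=\Delta(\om,\om';\alpha^*v,\alpha^*)\qquad\text{when }|v|=k.
\end{equation}
On one-sided sequences define
\[
\cL h(\om):=\sum_ap_a(\om)h(a\om),\qquad \cL_\xi h:=\cL\big(e^{i\xi\cdot\Theta^+}h\big).
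\]
Let $\om\wedge\om'$ be the longest common prefix of $\om$ and $\om'$, and let
\[
\|h\|_\theta:=\sup|h|+\sup_{\om\ne\om'}\theta^{-|\om\wedge\om'|}|h(\om)-h(\om')| .
\]

\begin{lemma}\label{L5}
There is $\xi_0$ such that $\|\cL_\xi^mh\|_{L^2(\nu)}\le K|\xi|^Ke^{-cm}\|h\|_\theta$ for all $|\xi|\ge\xi_0$ and $m\ge0$.
\end{lemma}

\begin{proof}
We choose, in this order: a small $\eps$, a large $A$, a large $K_1$, a large $R$ together with $k:=\lceil K_1\log R\rceil$, a small $\eta$, and a large $\xi_0$.

{\bf Step 1: cells.} The \emph{cell} of $\om$ is its shortest nonempty prefix $w$ with $D(w)\le\eps$. Letters satisfy $|\xi|\le D(a)\le K|\xi|$. By Lemma \ref{L4}(i), cells exist and have lengths between $2$ and $K\log(|\xi|/\eps)$.

For $\om,\om'$ in the same cell, let $d(\om,\om'):=D(\om\wedge\om')\le K\eps$. If $|v|=k$, then Lemma \ref{L4}(i) shows that $v\om,v\om'$ again share a cell, and that
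\begin{equation}\label{2.9}
d(v\om,v\om')\le K\theta^kd(\om,\om').
\end{equation}

Call a cell $w$ \emph{good} if $E(w)\le R$. Its last letter then has $\ell\le2R$, so $D(w)\ge\eps/(KR)$ by Lemma \ref{L4}(ii). Only finitely many words of a given length have $E\le R$, so the minimal length of a good cell tends to infinity with $\xi_0$. We may therefore assume $D_0(w)\ge\eps/(KR)$. With $v_i^\pm$ from Lemma \ref{L4}(iv), we then have
\begin{equation}\label{2.10}
D(wv)\ge R^{-K}\eps\qquad\text{for every prefix $v$ of $v_1^+$ or $v_2^+$}.
\end{equation}

{\bf Step 2: majorants.} We say that $G>0$ \emph{majorizes} $h$ if $|h|^2\le G$ and if, for all $\om,\om'$ in the same cell,
\[
G(\om)\le e^{Ad(\om,\om')}G(\om'),\qquad |h(\om)-h(\om')|\le A\,d(\om,\om')\sqrt{G(\om')}.
\]
Suppose this holds, and put $\bar h:=\cL_\xi^kh$ and $\bar G:=\cL^kG$. By Lemma \ref{L2}(iii), Lemma \ref{L4}(iii), \eqref{2.8}, \eqref{2.9}, and Jensen's inequality, $\bar G$ majorizes $\bar h$ with $K(1+A\theta^k)$ in place of $A$. For large $A$ and $k$, this constant is at most $A/4$.

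We claim that for each good cell $w$, the inequality $|\bar h|^2\le(1-\eta)\bar G$ holds on all of $[wv_1^+]$ or on all of $[wv_2^+]$. Suppose instead that it fails at points $\om^i\in[wv_i^+]$, $i=1,2$. With $g_v(\om):=e^{i\xi\cdot S_k\Theta^+(v\om)}h(v\om)$, we have the identity
\[
\bar G(\om)-|\bar h(\om)|^2=\sum_{|v|=k}p_v(\om)\Big(|g_v(\om)-\bar h(\om)|^2+G(v\om)-|h(v\om)|^2\Big).
\]
Extend $v_1^-,v_2^-$ to words $v_1,v_2$ of length $k$ by adding copies of $a_0$ on the left. Then $p_{v_j}\ge K^{-k}$. So for small $\eta$ and all $i,j\in\{1,2\}$, the identity gives
\[
\Big|\frac{g_{v_j}(\om^i)}{\bar h(\om^i)}-1\Big|\le K^k\sqrt\eta,\qquad G(v_j\om^i)\le2|h(v_j\om^i)|^2 .
\]
The second bound and \eqref{2.9} yield $|h(v_j\om^1)/h(v_j\om^2)-1|\le KA\theta^k\eps$. We now form the ratio $g_{v_1}(\om^1)g_{v_2}(\om^2)/\big(g_{v_1}(\om^2)g_{v_2}(\om^1)\big)$ and use \eqref{2.8}. This gives
\[
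\big|e^{i\xi\cdot\Delta(\om^1,\om^2;\alpha^*v_1,\alpha^*v_2)}-1\big|\le K\big(K^k\sqrt\eta+A\theta^k\eps\big).
\]
But $R^{-K}\eps\le|\xi\cdot\Delta|\le K\eps\le1$ by Lemma \ref{L4}(iii,iv). This is a contradiction when $K_1$ is large, independently of $R$, and $\eta$ is small. The claim follows.

Let $U$ be the union, over all good cells, of the cylinders selected by the claim. If two points of a cell are separated by $U$, then $d\ge R^{-K}\eps$ for them by \eqref{2.10}. Hence, for small $\eta$, the function $(1-\eta1_U)\bar G$ majorizes $\bar h$.

The constant $\|h\|_\theta^2$ majorizes $h$. Iterating the construction, we get sets $U_1,U_2,\dots$ of the same kind as $U$ such that
\begin{equation}\label{2.11}
\|\cL_\xi^{kM}h\|_{L^2}^2\le\|h\|_\theta^2\int\prod_{j=1}^M\big(1-\eta1_{U_j}\circ\sigma^{jk}\big)\,d\nu\qquad\text{for all }M\ge1 .
\end{equation}

{\bf Step 3: each good cell gives a gain.} Let $w^j$ be the cell of $\sigma^{jk}\om$, and let $t_j:=jk+|w^j|$. These are stopping times for the filtration $\mathcal F_t$ generated by $\om_0,\dots,\om_{t-1}$. Lemma \ref{L4}(i) gives
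\[
D(\om_{jk}\dots\om_{t_{j+1}-1})\le K\theta^k\eps .
\]
In particular, $t_j\le t_{j+1}$. Suppose $w^j$ is good. Comparison with \eqref{2.10} shows that by time $t_{j+1}$, the continuation of $w^j$ prescribed by $U_j$ has either been completed or been contradicted. Therefore $1_{U_j}\circ\sigma^{jk}$ is $\mathcal F_{t_{j+1}}$-measurable.

By Lemma \ref{L2}(i), its conditional expectation given $\mathcal F_{t_j}$ is at least $q:=R^{-K}$ when $w^j$ is good. So the product in \eqref{2.11}, divided by $(1-\eta q)^{\#\{j\le M\,:\,w^j\text{ good}\}}$, is a supermartingale. Consequently the integral in \eqref{2.11} is at most
\begin{equation}\label{2.12}
(1-\eta q)^{M/2}+\nu\big(\#\{j\le M: w^j\text{ is not good}\}\ge M/2\big).
\end{equation}

{\bf Step 4: most cells are good.} Let $M\ge K\log(|\xi|/\eps)$, so that $t_M\le2kM$. Call a letter \emph{rare} if $\ell(a)>R/5$, and put
\[
Z:=\sum_{0\le i<2kM,\ \om_i\text{ rare}}\log\ell(\om_i).
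\]
Suppose $w=w_1\dots w_m$ has $E(w)>R$. Since $2\sum_{j\ge1}2^{-j/2}<5$, some letter satisfies
\[
\ell(w_j)>\tfrac R5\,2^{\min\{j,\,m+1-j\}/2}.
\]
Thus an end of $w$ is within $2\log_2\ell(w_j)$ of a rare letter $w_j$. Only $O(Z)$ positions have this property.

Each position is the left end of at most one cell $w^j$. If $w^j$ and $w^{j'}$, with $j<j'$, have the same right end $i$, then Lemma \ref{L4} gives
\[
\frac{\eps}{K\ell(\om_i)}\le D(w^j)\le K\theta^{(j'-j)k}\eps .
\]
So position $i$ is the right end of at most $K\log(2\ell(\om_i))$ cells. Altogether, at most $KZ\log R$ of the cells $w^1,\dots,w^M$ are not good.

By Lemma \ref{L2}(i,ii), $\int e^{\delta Z}d\nu\le(1+KR^{-\delta})^{2kM}$. Hence the probability in \eqref{2.12} is at most
\[
\exp\Big(2KkR^{-\delta}M-\frac{\delta M}{2K\log R}\Big).
\]
Since $k=\lceil K_1\log R\rceil$, this is exponentially small in $M$ when $R$ is large. The lemma follows for $m\ge K\log|\xi|$. For smaller $m$ it holds because $\cL_\xi$ does not increase $L^2$ norms.
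\end{proof}

\section{Construction of the Mixing Flows}\label{S3}

\subsection{Flows on the blown-up mapping torus}

Let $\hat M:=(\hat S\times[0,1])/\big((p,1)\sim(Bp,0)\big)$. We denote by $s$ the last coordinate, by $V_0$ the suspension field, and by $\mu_0$ the product of area and $ds$. The boundary of $\hat M$ consists of four tori. Near each of them we use the coordinates $(x,y,s)\mapsto(p+(e^{-\lambda s}x,e^{\lambda s}y),s)$, where $p\in P$, $\lambda:=\log\Lambda$, and $s\in\R/\Z$. In the corresponding polar coordinates,
\begin{equation}\label{3.1}
V_0=\lambda r\cos2\varphi\,\partial_r-\lambda\sin2\varphi\,\partial_\varphi+\partial_s,\qquad \mu_0=r\,dr\,d\varphi\,ds .
\end{equation}
Write $\tau_*=(\tau_*^0,\tau_*')\in\R\times\R^n$. Take $\chi\in C_c^\infty((0,1);[0,2])$ with integral 1, and set
\[
m_*:=1+\chi(s)(\tau_*^0(p)-1),\qquad V_*:=V_0/m_*,\qquad g_*:=\chi(s)\tau_*'(p)/m_* .
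\]
Then $V_*$ preserves $m_*\mu_0$, and $(V_*,g_*,m_*)=(V_0,0,1)$ near $\partial\hat M$. The return map of $V_*$ to $\hat S=\{s=0\}$ is $B$, and the integral of $(1,g_*)$ over one return is $\tau_*$.

\begin{theorem}\label{T2}
Let $V$ be a smooth vector field on $\hat M$ that is tangent to $\partial\hat M$ and preserves $m\mu_0$ for some smooth $m>0$. Let $g:\hat M\to\R^n$ be smooth. If $(V,g)$ is close enough to $(V_*,g_*)$ in $C^2$, then the flow of $(V,g)$ on $\hat M\times\T^n$ is an exponential mixer.
\end{theorem}

We first deduce Theorem \ref{T1} from this result, and prove it afterwards.

\subsection{A braided pipe (no-flow case)}

Let $n=0$. Give $\hat M$ a second smooth structure $\check M$, in which $I:=r^2/2$ replaces $r$ as a coordinate. By \eqref{3.1}, $V_*$ is smooth on $\check M$ and $m_*\mu_0$ is a nondegenerate smooth volume there.

The involution $(p,s)\mapsto(-p,s)$ preserves both. It acts freely, because $P$ is exactly the fixed set of $p\mapsto-p$ on $S$. The quotient $\check M/\pm$ is the mapping torus of a diffeomorphism of a disc with three holes, which preserves the orientation and each boundary circle. Filling in the holes gives the mapping torus of an orientation preserving diffeomorphism of the disc, which is a solid torus. So $\check M/\pm$ is diffeomorphic to the closure of a domain $\Omega$ as in Theorem \ref{T1}(i). By Moser's theorem for manifolds with boundary \cite{Ba}, the diffeomorphism can be chosen to send our volume to a multiple of Lebesgue measure. Let $u_*$ be the image of $V_*$.

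A smooth field tangent to $\partial\Omega$ lifts to $\check M$ with normal component $a(I,\varphi,s)\,I\partial_I$, where $a$ is smooth. On $\hat M$ this component is $\frac12a(r^2/2,\varphi,s)\,r\partial_r$. Hence the lift to $\hat M$ is smooth and tangent to the boundary. The $C^2$ norm of $aI$ controls $a$, $Da$, $ID^2a$, and $I^{-1}$ times the integral in $I$ of $D^2(aI)$, but for the second derivatives of $ra$ along the boundary we need one further observation.

The only use of $C^2$-closeness near $\partial\hat S$ in Section \ref{S2} and the appendix is to ensure that $\|Df-B\|$ is small and that $f$ is $C^1(\hat S)$-close to $B$. Lemma \ref{L3}(ii) uses $C^2$-closeness only near the orbits $O_i$. Both requirements hold when the return map $(I,\varphi)\mapsto(I',\varphi')$ is $C^2$-close to $B$. Indeed, $I'/I$ is then $C^1$-close to its unperturbed value, and so is $r'/r=\sqrt{I'/I}$. Thus Theorem \ref{T2} also applies to fields that are smooth and $C^2$-close to $V_*$ on $\check M$.

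The map $\hat M\to\overline\Omega$ is smooth, so Lipschitz functions on $\Omega$ lift to Lipschitz functions with the same correlations. This proves Theorem \ref{T1}(i).

\subsection{Trigonometric polynomials on $\T^d$ (periodic case)}\label{S3.3}

Collapse each circle $\{r=0,\ \varphi=\text{const}\}$ in $\partial\hat M$ to a point. This produces a closed manifold $\mathcal N$, with coordinates $\zeta:=re^{2\pi is}$ and $\varphi$ near the link $\mathcal K:=\{\zeta=0\}$ of four circles. In these coordinates, \eqref{3.1} becomes
\begin{equation}\label{3.2}
\dot\zeta=(\lambda\cos2\varphi+2\pi i)\zeta,\qquad\dot\varphi=-\lambda\sin2\varphi,
\end{equation}
and $\mu_0$ is a constant multiple of the Euclidean volume. We use the topological result of \cite[Sections 4 and 5]{JZ} that \emph{$\mathcal N$ is diffeomorphic to $\T^3$}. By Moser's theorem, $V_*$ thus becomes a smooth divergence-free field $u_*$ on $\T^3$, and $g_*$ becomes a smooth function there.

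If a smooth field $u$ is tangent to $\mathcal K$, then its $\zeta$-component divided by $r$ is smooth in $(r,\varphi,s)$. So $u$ lifts to a smooth field on $\hat M$ tangent to the boundary, and the lifting is continuous from $C^3$ to $C^2$. Smooth positive densities lift to measures $m\mu_0$, and Lipschitz functions lift to Lipschitz functions. Theorem \ref{T2} now gives Theorem \ref{T1}(iii), and more generally the following statement.
\begin{quote}
$(*)$ Let $(u,g)$ be smooth and $C^3$-close to $(u_*,g_*)$. If $u$ is tangent to $\mathcal K$ and preserves a smooth positive density, then the flow of $(u,g)$ on $\T^3\times\T^n$ is an exponential mixer.
\end{quote}

Next we reduce tangency to finitely many equations. By \eqref{3.2}, $u_*$ has 16 hyperbolic equilibria, located at $\zeta=0$, $\varphi\in\frac\pi2\Z$. They divide $\mathcal K$ into 16 arcs. Each equilibrium has a one-dimensional stable or unstable manifold, and this manifold lies in $\mathcal K$.

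For smooth $u$ that is $C^5$-close to $u_*$, these one-dimensional manifolds persist. Over the $\varphi$-intervals of radius $\pi/3$ around the equilibria, they are $C^\infty$ graphs $\zeta=\gamma(\varphi)$ that depend continuously on $u$ in $C^5$. At the midpoint of each arc we take the difference of the two graphs defined there. This defines a continuous map
\[
u\mapsto\Gamma(u)\in\mathbb C^{16}=\R^{32}.
\]
If $\Gamma(u)=0$, then adjacent graphs are parts of one trajectory, so together they form a smooth invariant link $\{\zeta=\gamma(\varphi)\}$. With a fixed cutoff $\chi_1$ equal to 1 near $0$, the diffeomorphism $H(\zeta,\varphi):=(\zeta+\chi_1(\zeta)\gamma(\varphi),\varphi)$ maps $\mathcal K$ onto this link and is $C^5$-close to the identity. We apply $(*)$ to $(H^*u,g\circ H)$. It follows that $(u,g)$ is an exponential mixer whenever it is smooth and $C^5$-close to $(u_*,g_*)$, with $\nabla\cdot u=0$ and $\Gamma(u)=0$.

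It remains to solve $\Gamma(u)=0$ among trigonometric polynomials. On each arc, choose a narrow bump $\chi_2(\varphi)\ge0$ supported strictly between the initial equilibrium and the midpoint. Consider the two divergence-free fields
\[
\chi_2(\varphi)\nabla_\zeta^\perp(\chi_1\re\zeta),\qquad \chi_2(\varphi)\nabla_\zeta^\perp(\chi_1\operatorname{Im}\zeta).
\]
They affect only the component of $\Gamma$ that belongs to this arc. By the variation of constants formula, their first-order effects on it are linearly independent when the bump is narrow enough. We obtain fields $u_1,\dots,u_{32}$ such that
\[
\R^{32}\ni t\mapsto\Gamma\Big(u_*+\sum_jt_ju_j\Big)
\]
vanishes at $0$ and has an invertible derivative there. So it has degree $\pm1$ at $0$ on any small ball.

Fix such a ball, and replace $u_*,u_1,\dots,u_{32},g_*$ by Fourier truncations of high order. Truncation preserves the divergence-free condition and converges in $C^5$. The degree is therefore unchanged, and the new map has a zero in the ball. This zero gives a divergence-free trigonometric polynomial $(u,g)$ on $\T^{3+n}$ that is an exponential mixer.

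Adding a constant vector to $g$ only composes the flow with translations of $\T^n$, which does not affect Definition \ref{D1}. When $n\ge1$, a large constant removes all zeros. This proves Theorem \ref{T1}(ii).

\subsection{Continuous time and the proof of Theorem \ref{T2}}

We use Laplace transforms, as in \cite{Po,D}. Let $f$ be the return map of $V$ to $\hat S$, and let $\tau$ be the integral of $(1,g)$ over one return. The flux of $m\mu_0$ through $\hat S$ is $f$-invariant, so $(f,\tau)$ is admissible. Write $\Theta=(\Theta^0,\Theta')$ for the induced function on $\Pi$. By Lemma \ref{L2}(ii), the flow $\Phi_t$ of $V$ is the suspension of $(\sigma,\nu)$ with roof $\Theta^0$, up to a null set. We scale $\mu:=m\mu_0$ so that it equals $\nu\times dt$.

Let $F,G$ be functions on $\hat M\times\T^n$ with Lipschitz norms at most 1, and let $F$ have mean zero. Let $F_k$ and $G_k$ be their Fourier coefficients on $\T^n$ at frequencies $-k$ and $k$, respectively. With $g_t:=\int_0^tg\circ\Phi_{t'}\,dt'$, the correlation of $F$ and $G$ is $\sum_{k\in\Z^n}C_k(t)$, where
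\[
C_k(t):=\int_{\hat M}F_k\,(G_k\circ\Phi_t)\,e^{2\pi ik\cdot g_t}\,d\mu .
\]
By Parseval's identity, $\sum_{|k|>L}|C_k(t)|\le KL^{-2}$. Each $C_k$ is bounded by $K$ and has Lipschitz constant at most $K(1+|k|)$.

We claim that for some $c_*>0$, all the Laplace transforms $\hat C_k$ extend analytically to a neighborhood of $\{\re z\ge-c_*\}$, where
\begin{equation}\label{3.3}
|\hat C_k(z)|\le K(1+|z|+|k|)^K .
\end{equation}
Assume this for now. Convolve $C_k1_{t>0}$ with a smooth bump of width $\epsilon<1$, invert the Laplace transform, and move the contour to $\re z=-c_*$. For $t\ge1$ this gives
\[
\Big|\sum_kC_k(t)\Big|\le KL^{-2}+KL^K\big(\epsilon+\epsilon^{-K}e^{-c_*t}\big).
\]
Taking $\epsilon$ and then $L^{-1}$ to be suitable small powers of $e^{-t}$ proves the theorem.

To prove \eqref{3.3}, put $\xi:=(-\operatorname{Im}z,2\pi k)$ and $W:=(-z,2\pi ik)\cdot\Theta$. Splitting orbits at their visits to $\Pi$, we find for $\re z>0$ that
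\begin{equation}\label{3.4}
\hat C_k(z)=I_k(z)+\sum_{m\ge1}\int\phi\;e^{S_mW}\,(\psi\circ\sigma^m)\,d\nu,
\end{equation}
where
\[
\phi:=\int_0^{\Theta^0}e^{zt-2\pi ik\cdot g_t}F_k\circ\Phi_t\,dt,\qquad
\psi:=\int_0^{\Theta^0}e^{-zt+2\pi ik\cdot g_t}G_k\circ\Phi_t\,dt .
\]
The term $I_k$ comes from pairs of times that lie in one excursion from $\Pi$.

Let $|\re z|\le\delta_0$, with $\delta_0$ small. Since $\Theta^0\le K\log(2\ell(\om_0))$, the term $I_k$ is analytic and bounded, and $|\phi|,|\psi|\le K\ell(\om_0)^{\delta/2}$. On $[a]$, Gronwall's inequality bounds the Lipschitz constants of $\phi$ and $\psi$ by $K(1+|\xi|)\ell(a)^K$. We interpolate between these two bounds. If $\theta$ was chosen close enough to 1, then whenever $\om,\om'$ agree on $[-j,j]$,
\begin{equation}\label{3.5}
|\phi(\om)-\phi(\om')|+|\psi(\om)-\psi(\om')|\le K(1+|\xi|)\,\ell(\om_0)^\delta\,\theta^j .
\end{equation}
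Now replace $\Theta$ by $\Theta^+$ in $W$, and absorb the coboundary into $\phi$ and $\psi$. All these bounds remain valid.

Let $\mathcal Mh:=\cL(e^Wh)$, so that $\mathcal M=\cL_\xi$ when $\re z=0$. By Lemma \ref{L2}, we have $\cL|e^W|\le1+\delta_1$, where $\delta_1\to0$ as $\delta_0\to0$. We choose $\delta_0$ so that $\theta(1+\delta_1)<1$.

By \eqref{3.5} we can write $\psi=\sum_{j\ge0}\psi_j$, where $\psi_j$ depends only on the coordinates $\om_i$ with $i\ge-j$, is analytic in $z$, and satisfies $|\psi_j|\le K(1+|\xi|)\ell(\om_0)^\delta\theta^j$. Insert this into \eqref{3.4}. The terms with $m\le j$ converge absolutely, and their sum is $O(1+|\xi|)$.

For the other terms, let $h\circ\sigma$ be the conditional expectation of $\phi e^W$ given $\om_1,\om_2,\dots$. Lemma \ref{L2}(ii,iii) and \eqref{3.5} give $\|h\|_\theta\le K(1+|\xi|)$. The terms with $m>j$ add up to
\[
\int\Big(\sum_{m\ge0}\mathcal M^mh\Big)\Big(\sum_{j\ge0}e^{S_jW}\psi_j\circ\sigma^j\Big)d\nu .
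\]
After decreasing $\delta_0$, the second factor has $L^2$ norm $O(1+|\xi|)$. It remains to control the first factor in $L^2$.

Suppose first that $|\xi|\ge\xi_0+1$. For a fixed function $h$, the map $z\mapsto\mathcal M^mh\in L^2$ is analytic. Its norm is at most $(1+\delta_1)^m\|h\|_\theta$ when $|\re z|\le\delta_0$, and it obeys Lemma \ref{L5} on the nearby part of the imaginary axis. The two-constants theorem, applied on half-discs of radius $\delta_0$, gives
\[
\|\mathcal M^mh\|_{L^2}\le K|\xi|^Ke^{-cm/2}\|h\|_\theta
\]
in a narrower strip whose width does not depend on $\xi$. This proves \eqref{3.3} for such $\xi$.

Suppose now that $|\xi|\le\xi_0+1$. Here we use the spectral theory of Gibbs--Markov maps \cite{AD}. On the space with norm $\|\cdot\|_\theta$, the operators $\cL_\xi$ are quasi-compact with spectral radius at most 1. An eigenvalue of modulus one occurs only if $e^{i\xi\cdot\Theta^+}$ is a constant multiple of $\beta\circ\sigma/\beta$ for a H\"older function $\beta$ with $|\beta|=1$. In that case $\xi\cdot\Delta$ takes values in $2\pi\Z$. For $\xi\ne0$ this contradicts Lemma \ref{L4}(iii,iv), applied to $w=a_0^m$ with $m$ large. The operator $\cL_0$ has the simple eigenvalue 1 and a spectral gap.

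By Lemma \ref{L2}(ii), $\mathcal M$ depends analytically on $z$. For $k=0$, its leading eigenvalue has derivative $-\int\Theta^0d\nu\ne0$ at $z=0$. By compactness, $(1-\mathcal M)^{-1}$ is therefore analytic for these $\xi$ in a strip around the imaginary axis, except for a simple pole at $z=0$ when $k=0$. Finally, $\Phi_t$ is ergodic because $\sigma$ is, and $F_0$ has mean zero. So $z\hat C_0(z)\to0$ as $z\downarrow0$, and $\hat C_0$ has no pole. This proves \eqref{3.3}, and with it Theorems \ref{T2} and \ref{T1}. \qed

\section{Appendix: Derivatives of Cross Forms}

\begin{proof}[Proof of Lemma \ref{L1}]
We call a family of functions \emph{tame} if, for each $k\ge1$, their derivatives of order $k$ are uniformly bounded at the points under consideration. Let $\mathcal U:=\{r<r_1\}$ be a thin collar of $\partial\hat S$ that is disjoint from $Q$. Cut the orbit segment at each of its points outside $\mathcal U$. Every resulting piece is either a single step, or a passage $p_0,\dots,p_N$ in which exactly $p_1,\dots,p_{N-1}$ lie in $\mathcal U$. For single steps, the five functions in the lemma are tame by compactness.

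{\bf Step 1: passages.} The map $f$ is $C^1(\hat S)$-close to $B$. So on each boundary circle it has two attracting and two repelling fixed points, and every other boundary orbit runs from a repelling one to an attracting one. The coordinate $r$ is contracted at the repelling points and expanded at the attracting ones. Thus all four are saddles of $f$.

Near each saddle, let $\vartheta$ be the angular distance to its interior separatrix, which is a smooth curve. In a small box around the saddle,
\[
f(r,\vartheta)=\big(re^{a(r,\vartheta)},\ \vartheta e^{b(r,\vartheta)}\big),
\]
where $a,b$ are smooth, bounded away from zero, and of opposite signs. If $r_1$ is small, then a passage consists of a stay in the box of a repelling point, a bounded positive number of points outside the boxes, and a stay in the box of an attracting point. Either stay may be empty. Since the orbit leaves the collar in both time directions, $\vartheta\ne0$ during the stays.

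Use the chart $z=(\log r,\log|\vartheta|)$ in the boxes and $z=(\log r,\varphi)$ outside them. Let $p_m$ be a point of the passage outside the boxes. In the boxes, $f^{\pm1}$ has the form $z\mapsto z+\Psi(z)$, where all derivatives of $\Psi$ are $O(r+|\vartheta|)$. The sum of $r+|\vartheta|$ over a stay is bounded, as both variables change geometrically. The remaining steps are boundedly many, and they are tame together with their inverses. Hence the maps $z_m\mapsto z_j$ are tame, and their differentials have bounded inverses.

A smooth function on $\hat S$ has $z$-derivatives $O(r+|\vartheta|)$ in the boxes. So $p_0$, $p_N$, and $\Theta=\sum_j\tau(p_j)$ are tame functions of $z_m$.

We next show that the differential of $z_m\mapsto(x_N,y_0)$ has a bounded inverse. The vector $\partial/\partial\log r$ at $p_N$ has Euclidean length at least $r_1$. Its preimage at $p_m$ is bounded in the chart, so it has Euclidean length $O(r_m)$, where $r_m$ is the radial coordinate of $p_m$. Therefore $\|Df^{N-m}(p_m)\|\ge c/r_m$. Some nearly vertical vector at $p_m$ is contracted by $Df^{N-m}$, so every vector in the horizontal cone is expanded by at least $c/r_m$. In the same way, $Df^{-m}(p_m)$ expands every vector in the vertical cone by at least $c/r_m$.

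Split a vector at $p_m$ as $v=v^u+v^s$, with $dy_0(v^u)=0$ and $dx_N(v^s)=0$. The two parts stay in the horizontal and vertical cones, respectively, along the passage. Hence
\[
|dx_N(v)|+|dy_0(v)|\ge c\,(|v^u|+|v^s|)/r_m\ge c|v|/r_m .
\]
Since $|v|/r_m$ is the length of $v$ in the chart, the inverse is bounded.

It follows that $z_m$ is a tame function of $(x_N,y_0)$, and so are $X$, $Y$, and $\Theta$. Invariance of the measure gives
\[
\kappa(p_0)X_x=\kappa(p_N)Y_y=\kappa(p_m)\,r_m^2\,\Big|\det\frac{\partial z_m}{\partial(x_N,y_0)}\Big| .
\]
The determinant is tame and bounded above and below, and $\log r_m$ is a component of $z_m$. So $\log X_x$ and $\log Y_y$ are tame as well.

{\bf Step 2: concatenation.} Let the segment consist of $m$ pieces, with cross forms $X_j,Y_j,\Theta_j$. Relabel their endpoints as $(x_j,y_j)$, so that
\[
x_{j-1}=X_j(x_j,y_{j-1}),\qquad y_j=Y_j(x_j,y_{j-1}),\qquad1\le j\le m .
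\]
Regard $(x_m,y_0)$ as given, and put $\epsilon_j:=2^{-j}+2^{-(m-j)}$. By \eqref{2.2}, the linearization of the right-hand side has norm at most $\frac12$ in the supremum norm with weights $\epsilon_j^{-1}$. We differentiate the system and induct on the order. At each order, the source terms are products of lower order derivatives with bounded coefficients. So all derivatives of $(x_j,y_j)$ with respect to $(x_m,y_0)$ are $O(\epsilon_j)$. Since $\sum_j\epsilon_j\le4$, the functions $X$, $Y$, and $\Theta=\sum_j\Theta_j(x_j,y_{j-1})$ are tame.

Finally, let $\gamma_j$ be the slope at $(x_j,y_j)$ of the image of the horizontal direction at $(x_0,y_0)$. These slopes solve the contracting recursion \eqref{2.3} with $\gamma_0=0$, so all their derivatives are also $O(\epsilon_j)$. Hence
\[
\log X_x=\sum_{j=1}^m\big[\log X_{j,x}-\log(1-\gamma_{j-1}X_{j,y})\big]
\]
is tame. The argument for $\log Y_y$ is symmetric.
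\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AD} J. Aaronson and M. Denker. Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps. \emph{Stoch. Dyn.} 1 (2001).
\bibitem{AW} R. Adler and B. Weiss. Similarity of automorphisms of the torus. \emph{Mem. Amer. Math. Soc.} 98 (1970).
\bibitem{ACM} G. Alberti, G. Crippa, and A. Mazzucato. Exponential self-similar mixing by incompressible flows. \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem{AM} V. Ara\'ujo and I. Melbourne. Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor. \emph{Ann. Henri Poincar\'e} 17 (2016).
\bibitem{ArM} A. Arbieto and C. Matheus. A pasting lemma and some applications for conservative systems. \emph{Ergodic Theory Dynam. Systems} 27 (2007).
\bibitem{AGY} A. Avila, S. Gou\"ezel, and J.-C. Yoccoz. Exponential mixing for the Teichm\"uller flow. \emph{Publ. Math. IH\'ES} 104 (2006).
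\bibitem{Ba} A. Banyaga. Formes-volume sur les vari\'et\'es \`a bord. \emph{Enseign. Math.} 20 (1974).
\bibitem{BBP} J. Bedrossian, A. Blumenthal, and S. Punshon-Smith. Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations. \emph{Ann. Probab.} 50 (2022).
\bibitem{BCG} A. Blumenthal, M. Coti Zelati, and R. Gvalani. Exponential mixing for random dynamical systems and an example of Pierrehumbert. \emph{Ann. Probab.} 51 (2023).
\bibitem{BAS} P. Boyland, H. Aref, and M. Stremler. Topological fluid mechanics of stirring. \emph{J. Fluid Mech.} 403 (2000).
\bibitem{CL} G. Crippa and C. De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.} 616 (2008).
\bibitem{D} D. Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math.} 147 (1998).
\bibitem{DKR} D. Dolgopyat, A. Kanigowski, and F. Rodriguez Hertz. Exponential mixing implies Bernoulli. \emph{Ann. of Math.} 199 (2024).
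\bibitem{ELM} T. Elgindi, K. Liss, and J. Mattingly. Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\T^2$. \emph{Duke Math. J.} 174 (2025).
\bibitem{EZ} T. Elgindi and A. Zlato\v s. Universal mixers in all dimensions. \emph{Adv. Math.} 356 (2019).
\bibitem{FH} P. Foulon and B. Hasselblatt. Zygmund strong foliations. \emph{Israel J. Math.} 138 (2003).
\bibitem{F} D. Fried. Transitive Anosov flows and pseudo-Anosov maps. \emph{Topology} 22 (1983).
\bibitem{G} M. Gerber. Conditional stability and real analytic pseudo-Anosov maps. \emph{Mem. Amer. Math. Soc.} 321 (1985).
\bibitem{JZ} N. Jiang and W. Zhang. A smooth autonomous flow with exponential mixing on the three-torus. \emph{Preprint}, arXiv:2610.15717.
\bibitem{MU} R. D. Mauldin and M. Urba\'nski. Gibbs states on the symbolic space over an infinite alphabet. \emph{Israel J. Math.} 125 (2001).
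\bibitem{PY} J. Palis and J.-C. Yoccoz. Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles. \emph{Publ. Math. IH\'ES} 110 (2009).
\bibitem{PT} J. Plante and W. Thurston. Anosov flows and the fundamental group. \emph{Topology} 11 (1972).
\bibitem{Po} M. Pollicott. On the rate of mixing of Axiom A flows. \emph{Invent. Math.} 81 (1985).
\bibitem{Pu} C. Pugh. On a theorem of P. Hartman. \emph{Amer. J. Math.} 91 (1969).
\bibitem{T} M. Tsujii. Exponential mixing for generic volume-preserving Anosov flows in dimension three. \emph{J. Math. Soc. Japan} 70 (2018).
\bibitem{TZ} M. Tsujii and Z. Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing. \emph{Ann. of Math.} 197 (2023).
\bibitem{YZ} Y. Yao and A. Zlato\v s. Mixing and un-mixing by incompressible flows. \emph{J. Eur. Math. Soc.} 19 (2017).
\end{thebibliography}
\end{document}
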